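\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\def\cL{{\mathcal L}} \def\cK{{\mathcal K}} \def\cH{{\mathcal H}}
\def\cM{{\mathcal M}} \def\cR{{\mathcal R}} \def\cS{{\mathcal S}}
\def\fS{{\mathfrak S}} \def\fL{{\mathfrak L}} \def\fB{{\mathfrak B}}
\def\fm{{\mathfrak m}}
\def\ZZ{{\mathbb Z}} \def\RR{{\mathbb R}} \def\CC{{\mathbb C}}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\ztr{Z^{\rm (tr)}_N}
\def\la{\langle} \def\ra{\rangle}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\large\bf The Trivial Connection Contribution to Witten's Invariant\\
and the Fundamental Group of a Marked Homology Sphere}

\bigskip
{\bf Abstract}
\end{center}
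\begin{quotation}
We prove that the trivial connection contribution to Witten's $SU(N)$
invariants determines the fundamental group of an integer homology
sphere, once it is known for the knots in a handlebody which carries
generators of that group. The handlebody may be knotted arbitrarily.
These perturbative invariants therefore determine an irreducible
homology sphere up to orientation. The proof rests on a lower bound
for Witten's invariant localized by Wilson loops at an irreducible flat
connection. The bound holds for every closed oriented 3-manifold and
requires no nondegeneracy of the connection.
\end{quotation}

\section{Introduction}

Consider a closed oriented 3-manifold $M$ and a framed oriented link
$\cL\subset M$ with components $\cL_1,\ldots,\cL_m$. Witten~\cite{Wi}
associated to them the $SU(N)$ Chern-Simons integral
\begin{equation}
Z(M,\cL;k)=\int[{\mathcal D}A]\;e^{2\pi i k\,{\rm CS}(A)}
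\prod_{j=1}^m\Tr\,{\rm Pexp}\oint_{\cL_j}A .
\end{equation}
We use the rigorous definition of this invariant due to Reshetikhin and
Turaev~\cite{RT}. All link components carry the fundamental
representation. Our notation is
\begin{equation}
K=k+N,\qquad q=e^{2\pi i/K},\qquad
\tau_K(M,\cL)=\frac{Z(M,\cL;k)}{Z(S^3;k)} .
\end{equation}

At large $K$ every component of the space of flat connections is
expected to produce its own asymptotic series. If $M$ is an integer
homology sphere ($\ZZ$HS), then the series of the trivial connection has
a definition which does not depend on this expectation. We normalize it
in the same way as $\tau_K$ and denote it by $\ztr(M,\cL)$. For the empty
link it is the series of Ohtsuki~\cite{Oh} and Le~\cite{Le}.
Rozansky~\cite{Ro} found surgery formulas for it in the case $N=2$ and
deduced that the coefficients $S_n(M)$ of its logarithm are finite type
invariants.

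The main question about these invariants is how much of the manifold
they retain. It is conjectured that finite type invariants distinguish
all integer homology spheres~\cite[Chapters 10, 11]{Pr}. This is known
for Seifert spheres~\cite{BL}, while the $SU(2)$ invariants of the empty
link do not classify 3-manifolds~\cite{Li}. The difficulty is that
perturbation theory has no evident access to $\pi_1(M)$. This group has
no nontrivial nilpotent quotients, and the trivial connection has no
flat deformations.

In this paper we show that $\pi_1(M)$ can nevertheless be recovered from
the trivial connection contribution if Wilson loops are included. Let
$V$ be a handlebody. We call an orientation preserving embedding
$i:V\to M$ a {\em marking} if $i_*:\pi_1(V)\to\pi_1(M)$ is onto. Thus a
marking is a neighborhood of an arbitrarily knotted bouquet of
generators. Suppose that two $\ZZ$HS are marked by the same handlebody
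and that
\begin{equation}\label{hyp}
\ztr(M,i(\cK))=\ztr(M',i'(\cK))
\end{equation}
for all $N\geq2$ and all framed oriented knots $\cK\subset V$. We prove
that
\begin{equation}\label{concl}
\ker i_*=\ker i'_* .
\end{equation}
In other words, the perturbative invariants determine the relations
among the generators. It follows that $M$ and $M'$ have the same prime
summands up to orientation. We do not settle the conjecture for unmarked
manifolds, since Wilson loops are essential to our argument.

The closest earlier results are the following. A power series version of
the HOMFLY polynomial in homology spheres was constructed by Kalfagianni
and Lin~\cite{KL}. Garoufalidis and Le~\cite{GL} lifted the invariants
of links in a $\ZZ$HS to the Habiro ring, and used large $K$ asymptotics
to study their linear independence in an example. Quantum invariants are
known to detect mapping classes of surfaces~\cite{An,FWW,MN}, which is
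close in spirit to the special case of our result in which the
complement of $V$ is a handlebody. The idea of locating a quantum state
on the moduli space of flat connections was developed by Charles and
March\'e~\cite{CM} for $SU(2)$ and knot complements. What we need, and
prove here, is a {\em lower} bound which is valid for all $N$, for all
$M$ and at arbitrarily degenerate irreducible connections.

In Section~\ref{s2} we collect the results that we quote, define a
localized Witten invariant and state two estimates for it. In
Section~\ref{s3} we magnify the moduli space of a Heegaard surface by
the factor $\sqrt K$ around an irreducible connection. We show that the
state space turns into a single harmonic oscillator, and that handlebody
states have nonzero limits in it. In Section~\ref{s4} we prove the two
estimates. In Section~\ref{s5} we deduce eq.~(\ref{concl}) and its
corollaries. Section~\ref{s6} describes what remains open.

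\section{Wilson Loop Operators}\label{s2}

\subsection{The Trivial Connection Contribution}

Let $\widehat{\ZZ[q]}=\varprojlim\ZZ[q]/((1-q)\cdots(1-q^r))$ be the
Habiro ring. Its elements have values at all roots of unity, and the
Taylor expansion map $\widehat{\ZZ[q]}\to\ZZ[[q-1]]$ is
injective~\cite{Ha1}. The following result is due to Habiro~\cite{Ha2}
and Habiro and Le~\cite{HL}. Its extension to links is in~\cite{GL}.

\begin{proposition}\label{habiro}
For a framed oriented link $\cL$ in a $\ZZ$HS $M$ and for $N\geq 2$ there
is an element of $\widehat{\ZZ[q]}\otimes_{\ZZ[q]}\ZZ[q^{1/2N}]$ whose
value at $q^{1/2N}=e^{i\pi/NK}$ is $\tau_K(M,\cL)$ for every $K>N$.
\end{proposition}

We define $\ztr(M,\cL)$ as the Taylor series of this element at
$q^{1/2N}=1$. For the empty link this agrees with the definitions
of~\cite{Oh,Le}, see~\cite{Ha2,HL}.

\begin{corollary}\label{series}
If $\ztr(M,\cL)=\ztr(M',\cL')$, then $\tau_K(M,\cL)=\tau_K(M',\cL')$ for
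all $K>N$.
\end{corollary}

We have to check that the Taylor map remains injective after $q^{1/2N}$
is adjoined. This holds if $T^{2N}-q$ is irreducible over the fraction
field of $\ZZ[[q-1]]$. The ring $\ZZ[[q-1]]$ is integrally closed. The
first two Taylor coefficients show that it contains neither a $p$th root
of $q$ for a prime $p$ nor a square root of $-q$. So the standard
criterion for irreducibility of binomials applies.

\subsection{The Classical Limit}

From here until the end of Section~\ref{s4} the number $N$ is fixed and
$M$ is any closed connected oriented 3-manifold.

For a compact connected manifold $X$ let $\cR(X)$ be the algebra of
conjugation invariant functions on the scheme
${\rm Hom}(\pi_1(X),SL(N,\CC))$. It is generated by finitely many traces
$W_\gamma(\rho)=\Tr\rho(\gamma)$~\cite{Pc}. The antilinear involution
$W_\gamma\mapsto W_{\gamma^{-1}}$ acts as complex conjugation on unitary
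representations. We call its fixed elements real.

Choose a Heegaard surface $\Sigma\subset M$ of genus $g\geq2$ and put
$\cR=\cR(\Sigma)$. Let $I_u,I_v\subset\cR$ be the kernels of the
restrictions to the two handlebodies. Taking invariants of a reductive
group is exact, so
\begin{equation}\label{RM}
\cR(M)=\cR/(I_u+I_v).
\end{equation}
Let $\cM$ be the space of conjugacy classes of {\em irreducible}
representations $\pi_1(\Sigma)\to SU(N)$. It is a connected manifold of
dimension $2n$, where
\begin{equation}
n=(N^2-1)(g-1),
\end{equation}
with the symplectic form $\omega(\alpha,\beta)=\pm\frac1{4\pi^2}
\int_\Sigma\Tr\alpha\wedge\beta$ and the measure $\mu=|\omega^n|/n!$
\cite{NS,Go1}. Every $\rho\in\cM$ is a smooth point of ${\rm Spec}\,\cR$.
If $\fm$ is its maximal ideal, then $\fm/\fm^2=T^*_\rho\cM\otimes\CC$. If
$\rho$ extends over the first handlebody, then the differentials of the
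real elements of $I_u$ form a Lagrangian subspace of $T^*_\rho\cM$, and
similarly for $I_v$.

The Reshetikhin-Turaev theory is unitary~\cite{Tu,We}. It assigns a
Hilbert space $\cH_K$ to $\Sigma$ and an operator $\hat\cL$ to every link
$\cL\subset\Sigma\times[0,1]$. Let $u,v\in\cH_K$ be the vectors of the two
handlebodies, rescaled to unit length. Then
\begin{equation}\label{glue}
\tau_K(M,\cL)=c_K\la v,\hat\cL u\ra,\qquad |c_K|=Z(S^3;k)^{-g},
\end{equation}
where $c_K$ is independent of $\cL$. The number $|c_K|$ lies between $1$
and a power of $K$.

Let $\fS$ be the $SU(N)$ skein algebra of $\Sigma$~\cite{Si}, with
convergent power series in $K^{-1}$ as coefficients. It is spanned by
links. Its relations hold in the Reshetikhin-Turaev theory, and they
include
\begin{equation}\label{skein}
q^{1/2N}\cL_+-q^{-1/2N}\cL_-=(q^{1/2}-q^{-1/2})\,\cL_0 .
\end{equation}
An element of $\fS$ acts on $\cH_K$ for all large $K$. From now on an
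``operator'' means such a sequence of operators, ``bounded'' means bounded
uniformly in $K$, and $C$ denotes constants independent of $K$. We will
use these known properties.

\begin{proposition}\label{facts}
\begin{itemize}
\item[\rm(a)] The elements of $\fS$ are bounded, and $\fS$ is closed under
taking adjoints.
\item[\rm(b)] Setting $K^{-1}=0$ and replacing each knot by its trace
defines an epimorphism $\sigma:\fS\to\cR$ with kernel $K^{-1}\fS$. It
takes adjoints to conjugates.
\item[\rm(c)] For $x,y\in\fS$ we have $[x,y]=K^{-1}w$ with $w\in\fS$ and
$\sigma(w)=\frac{i}{2\pi}\{\sigma(x),\sigma(y)\}$ on $\cM$.
\item[\rm(d)] Every element of $I_u$ equals $\sigma(x)$ for some $x\in\fS$
with $xu=0$. The same holds for $I_v$ and $v$.
\item[\rm(e)] As $K\to\infty$, $\la u,xu\ra$ tends to the Haar integral of
$\sigma(x)$ over the space $SU(N)^g$ of representations of the
handlebody group. The same holds for $v$.
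\item[\rm(f)] $K^{-n}\dim\cH_K\to\mu(\cM)<\infty$.
\end{itemize}
\end{proposition}

We recall the reasons. For (a), cut a link into braids, cups and caps.
Braids act unitarily, and a cup has norm at most $\sqrt N$ because its
product with its adjoint is an unknot. The adjoint of a link is its
mirror image with reversed orientation.

Part (b) is Sikora's theorem~\cite{Si} that the skein module of a
3-manifold $X$ at $q^{1/2N}=1$ is $\cR(X)$. For (c), eq.~(\ref{skein})
gives
$\cL_+-\cL_-=\frac{2\pi i}{K}(\cL_0-\frac1N\cL_+)+O(K^{-2})$.
The expression in parentheses, summed over the crossings with signs, is
Goldman's bracket for the trace form~\cite{Go2}. This bracket is
$1/4\pi^2$ times the bracket of $\omega$, if the sign of $\omega$ is chosen
accordingly.

For (d), take any lift of the given element to $\fS$. By Sikora's theorem
its image in the skein module of the handlebody is divisible by $K^{-1}$.
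Since $\fS$ maps onto that module, the lift can be corrected by an
element of $K^{-1}\fS$ so that the image vanishes.

In (e) the left side is the normalized invariant of a link in
$\#^gS^1\times S^2$. It is computed by inserting the projector on invariant
vectors at each of $g$ spheres. For a fixed link these projectors tend to
the classical ones, which are Haar averages (cf.~\cite{MN}). Finally, (f)
is the agreement of the Verlinde formula with Witten's formula for the
symplectic volume~\cite{Wi2,Lu}.

\subsection{The Localized Invariant}

Let $\cL\subset M$ have $m$ components. We let a monomial
$\prod_jW_j^{r_j}\overline W_j^{\,r'_j}$ stand for the cable which
consists of $r_j$ parallel and $r'_j$ antiparallel copies of each $\cL_j$.
For $a\in\CC^m$ we define the {\em localized invariant}
\begin{equation}\label{loc}
\tau_K(M,\cL;a)=\tau_K\Big(M,\;\exp\Big[-K\sum_{j=1}^m
(W_j-a_j)(\overline W_j-\overline a_j)\Big]\Big)
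\end{equation}
by expanding the exponential in a power series.

This series converges. Indeed, add arcs to $\cL$ so as to get a connected
graph whose complement is a handlebody, and push $\cL$ along its framing
to the boundary of a neighborhood of the graph. Then $\cL$ lies on a
Heegaard surface $\Sigma$ and has the framing of that surface. The
operators $\hat\cL_j$ and their adjoints all commute, because they come
from disjoint curves. Define commuting self-adjoint operators
$X_1,\ldots,X_{2m}$ by
\begin{equation}\label{X}
X_{2j-1}+iX_{2j}=\sqrt K\,(\hat\cL_j-a_j).
\end{equation}
By eq.~(\ref{glue}),
\begin{equation}\label{Phi}
\tau_K(M,\cL;a)=c_K\la v,\Phi u\ra,\qquad
\Phi=\exp\Big(-\sum_{l=1}^{2m}X_l^2\Big).
\end{equation}
The next two sections are devoted to the following estimates.

\begin{proposition}\label{upper}
Suppose that no representation $\rho:\pi_1(M)\to SL(N,\CC)$ satisfies
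$\Tr\rho(\cL_j)=a_j$ for all $j$. Then $\tau_K(M,\cL;a)=O(K^{-r})$ for
every $r$.
\end{proposition}

\begin{proposition}\label{lower}
Suppose that the traces of the components of $\cL$ generate $\cR(M)$, and
that $a_j=\Tr\rho(\cL_j)$ for an irreducible representation
$\rho:\pi_1(M)\to SU(N)$. Then there is a number $r$ such that
$|\tau_K(M,\cL;a)|\geq K^{-r}$ for all large $K$.
\end{proposition}

\section{The Neighborhood of an Irreducible Connection}\label{s3}

\subsection{Oscillator Norms}

Put $\fL=\sqrt K\,\fS$ and $\fB=\fS+K^{-1/2}\fS$. The elements of $\fB$ are
bounded, and Proposition~\ref{facts}(c) gives
\begin{equation}\label{comm}
[\fL,\fL]\subset\fB,\qquad[\fL,\fB]\subset\fB .
\end{equation}
The following definition imitates Beals' description of
pseudodifferential operators~\cite{Be}.

\begin{definition}
An operator is tame if it is bounded and all of its iterated commutators
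with elements of $\fL$ are bounded.
\end{definition}

Tame operators form an algebra which contains $\fB$. It is closed under
adjoints and under commutators with $\fL$.

\begin{lemma}\label{schw}
If $X=(X_1,\ldots,X_l)$ are commuting self-adjoint elements of $\fL$ and
$\phi$ is a Schwartz function, then $\phi(X)$ is tame.
\end{lemma}

Let $E(\xi)=e^{i\xi\cdot X}$. For $A\in\fL$,
\begin{equation}
[A,E(\xi)]=i\int_0^1E(t\xi)\,[A,\xi\cdot X]\,E((1-t)\xi)\,dt .
\end{equation}
By induction and eq.~(\ref{comm}), an $r$-fold commutator of $E(\xi)$ has
norm at most $C(1+|\xi|)^r$. The lemma follows by Fourier inversion.

\medskip
Choose real generators $f_1,\ldots,f_d$ of $\cR$ and self-adjoint lifts
$\hat f_i\in\fS$. For $\rho\in\cM$ put
\begin{equation}
Y_i=\sqrt K\,(\hat f_i-f_i(\rho)),\qquad H=1+\sum_iY_i^2,\qquad
R=H^{-1},\qquad \|\psi\|_t=\|H^{t/2}\psi\| .
\end{equation}
We say that an operator $T$ has {\em order} $r$ if
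$\|T\psi\|_t\leq C_t\|\psi\|_{t+r}$ for all real $t$. The symbol $O_r$
denotes any such operator. The commutators of the $Y_i$ do not depend on
$\rho$, and the numbers $f_i(\rho)$ are bounded. For this reason all
estimates of this subsection are uniform in $\rho$, which may therefore
depend on $K$.

\begin{lemma}\label{orders}
Tame operators have order $0$, and $Y_i$ has order $1$. The operators $R$
and $Y_iR$ and all their iterated commutators with $\fL$ have order $-1$.
For $A\in\fL$ the operator $[A,R]$ has order $-3$.
\end{lemma}

The operators $R$ and $Y_iR$ have norm at most $1$. If $A$ is tame or
belongs to $\fL$, then
\begin{equation}\label{HA}
[H,A]=\sum_i\big(2[Y_i,A]\,Y_i+[Y_i,[Y_i,A]]\big),\qquad
[A,R]=R\,[H,A]\,R .
\end{equation}
Hence the algebra generated by $\fB$, $R$ and the $Y_iR$ is closed under
commutators with $\fL$. So $R$ and $Y_iR$ are tame.

If $A$ is tame, then $HAR=A+[H,A]R$ is tame by eq.~(\ref{HA}). Taking
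adjoints we see that $RAH$ is tame too. Thus $H^jAH^{-j}$ is bounded for
all $j\in\ZZ$. In the same way $H^jY_iH^{-j}-Y_i$ is tame. Together with
$\|Y_i\psi\|\leq\|\psi\|_1$, this proves the first two assertions for even
$t$. Interpolation gives them for all $t$.

By eq.~(\ref{HA}), an iterated commutator of $R$ or $Y_iR$ is a sum of
terms $TRT'$ and $TY_jRT'$ with tame $T,T'$. These have order $-1$. The
last assertion also follows from eq.~(\ref{HA}), and the lemma is proved.

\medskip
Let $x\in\fS$ and write $\sigma(x)=F(f_1,\ldots,f_d)$ for a polynomial $F$.
Then $x$ differs from $F(\hat f)$ by an element of $K^{-1}\fS$, whatever
the ordering of the factors. The Taylor formulas of first and second
order at the point $f(\rho)$ give
\begin{equation}\label{taylor}
\sqrt K\big(x-\sigma(x)(\rho)\big)=O_1,\qquad
\sqrt K\big(x-\sigma(x)(\rho)\big)=\sum_i\partial_iF(f(\rho))\,Y_i
+K^{-1/2}O_2 .
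\end{equation}
In particular, the operator $H'$ built from other generators and lifts has
order $2$. So $\|H'^j\psi\|\leq C\|H^j\psi\|$ for $j\geq0$, and conversely.
By interpolation and duality, the norms $\|\cdot\|_t$ are independent of
these choices up to uniform equivalence.

\subsection{The Limit of Large $K$}\label{limit}

Fix a free ultrafilter on the set of levels, and write $\lim$ for the
limit along it. Let $\rho_K$ be a sequence in a compact subset of $\cM$,
let $\rho=\lim\rho_K$, and build $Y_i$ and $H$ from $\rho_K$. Consider the
sequences of vectors $\psi\in\cH_K$ which are bounded in every norm
$\|\cdot\|_t$. Let $\cS$ be the inner product space obtained from them by
factoring out those with $\lim\|\psi\|=0$. Since
$\|\psi\|_t^2\leq\|\psi\|\,\|\psi\|_{2t}$, every operator of finite order
acts on $\cS$.

By eq.~(\ref{taylor}), an element $x\in\fS$ acts as the number
$\sigma(x)(\rho)$. The same equation with $x=0$ shows that the $Y_i$
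satisfy all linear relations which hold among the differentials $df_i$ at
$\rho$. Therefore $Y_i=Y(df_i)$ for a linear map $Y$ from $T^*_\rho\cM$ to
symmetric operators on $\cS$. Proposition~\ref{facts}(c) becomes the
canonical commutation relation
\begin{equation}\label{ccr}
[Y(\alpha),Y(\beta)]=\frac{i}{2\pi}\{\alpha,\beta\}.
\end{equation}
The quadratic form $\sum(df_i)^2$ is positive definite. Its symplectic
normal form gives
\begin{equation}\label{osc}
H=e(\rho)+2\sum_{j=1}^n\nu_j(\rho)\,A_j^*A_j\quad\mbox{on }\cS,\qquad
[A_j,A_l^*]=\delta_{jl},\quad [A_j,A_l]=0 .
\end{equation}
Here the $\nu_j$ are positive continuous functions on $\cM$, and
$e=1+\sum\nu_j$.

The operators $A_j$ lower the eigenvalues of $H$, which are positive.
Hence every eigenvalue of $H$ on $\cS$ lies in the discrete set
$e+2\sum\nu_j\ZZ_{\geq0}$. By induction on the eigenvalue,
eq.~(\ref{osc}) also shows that every eigenvector is a sum of vectors
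obtained by applying the $A_j^*$ to {\em ground states}, that is, to
vectors killed by all $A_j$.

A sequence of unit eigenvectors of $H$ in $\cH_K$ with bounded eigenvalues
defines an eigenvector in $\cS$. So in any bounded interval the spectrum
of $H$ on $\cH_K$ concentrates near that discrete set. For the spectral
projector $1_{H>\Lambda}$ we have
\begin{equation}\label{trunc}
\|1_{H>\Lambda}\,\psi\|_{t}\leq\Lambda^{-1/2}\|\psi\|_{t+1}.
\end{equation}
It follows that the eigenvectors span a dense subspace of $\cS$ in each of
the norms $\lim\|\cdot\|_t$.

\subsection{Uniqueness of the Ground State}

So far $\cS$ could be a sum of several oscillators. In that case two
handlebody states might lie in different summands and be orthogonal. We
exclude this by counting coherent states.

\begin{proposition}\label{one}
The space of ground states in $\cS$ has dimension at most $1$.
\end{proposition}

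Choose a compact connected set $\Omega\subset\cM$ which contains all
$\rho_K$ and satisfies $\mu(\Omega)>\frac12\mu(\cM)$. Let $\nu>0$ be the
minimum of all $\nu_j$ on $\Omega$. For $\theta\in\Omega$ write $H_\theta$
for the operator $H$ centered at $\theta$. When $K$ is large, the number
$e(\theta)+\nu$ is not an eigenvalue of $H_\theta$ for any $\theta\in\Omega$.
Otherwise a sequence of counterexamples would contradict
Subsection~\ref{limit} for a suitable ultrafilter. Let $\Pi_\theta$ be the
spectral projector of $H_\theta$ for the eigenvalues below $e(\theta)+\nu$.
It is continuous in $\theta$, so its rank $d_K$ is constant on $\Omega$.
The ground states are the limits of vectors in the images of
$\Pi_{\rho_K}$. Thus it suffices to show that $d_K\leq1$ for large $K$.

The operators $Y_i$ and $Y'_i$ centered at $\theta$ and $\theta'$ differ by
the number $\sqrt K(f_i(\theta')-f_i(\theta))$. Expand
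$\Pi_\theta(Y_i-Y'_i)^r\Pi_{\theta'}$ by the binomial formula. By
Lemma~\ref{orders} each term is bounded, and so
\begin{equation}\label{decay}
\|\Pi_\theta\Pi_{\theta'}\|\leq
C_r\big(1+\sqrt K\,|f(\theta)-f(\theta')|\big)^{-r}
\end{equation}
for every $r$. Note that $f$ embeds $\cM$ in $\RR^d$.

Now fix $\theta$ and $z\in T_\theta\cM$, and let $\theta'=\theta+z/\sqrt K$
in a local chart. Take unit vectors $\phi,\phi'$ in the images of
$\Pi_\theta,\Pi_{\theta'}$. In the limit space centered at $\theta$ they
satisfy $A_j\phi=0$ and $A_j\phi'=\alpha_j(z)\phi'$. By eq.~(\ref{ccr}),
$\alpha_j=\sqrt\pi\,(x_j+ip_j)$ for some Darboux coordinates $x_j,p_j$ on
$T_\theta\cM$. The vectors $A^{*\beta}\phi/\sqrt{\beta!}$ are orthonormal,
and $\la A^{*\beta}\phi,\phi'\ra=\alpha^\beta\la\phi,\phi'\ra$. Bessel's
inequality gives $|\la\phi,\phi'\ra|^2\leq e^{-|\alpha(z)|^2}$. This holds
for every ultrafilter, hence
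\begin{equation}\label{overlap}
\limsup_{K\to\infty}\|\Pi_\theta\Pi_{\theta'}\|^2\leq e^{-|\alpha(z)|^2}.
\end{equation}
The integral of the right side over $T_\theta\cM$ is $1$.

Consider the positive operator $B=K^n\int_\Omega\Pi_\theta\,d\mu(\theta)$.
We have
$\Tr\Pi_\theta\Pi_{\theta'}\leq d_K\|\Pi_\theta\Pi_{\theta'}\|^2$. We apply
Fatou's lemma to eq.~(\ref{overlap}), using eq.~(\ref{decay}) as a
majorant, and find
\begin{equation}
\Tr B=d_KK^n\mu(\Omega),\qquad
\Tr B^2\leq d_KK^n\mu(\Omega)\,(1+o(1)).
\end{equation}
Since $(\Tr B)^2\leq\dim\cH_K\cdot\Tr B^2$, we get
$\dim\cH_K\geq d_KK^n\mu(\Omega)(1-o(1))$. In view of
Proposition~\ref{facts}(f) and the choice of $\Omega$, this forces $d_K<2$
for large $K$. The proposition is proved.

\subsection{Handlebody States}

From now on $\rho$ does not depend on $K$. We show that a handlebody state
does not escape to the highly excited states of the oscillator. The
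method is a commutator with the generator of dilations, as in the radial
estimates of scattering theory~\cite{Me}.

\begin{proposition}\label{tight}
If $\rho\in\cM$ extends over the handlebody of $u$, then
\begin{equation}\label{tighteq}
K^n\|u\|_{-n}^2\to\infty,\qquad\|u\|_{-n}\leq C\|u\|_{-n-1}.
\end{equation}
\end{proposition}

The operator $H/K$ belongs to $\fS$, and its image under $\sigma$ is
$F=\sum(f_i-f_i(\rho))^2$. By Proposition~\ref{facts}(e) and polynomial
approximation, for any $\delta>0$
\begin{equation}
K^n\|u\|^2_{-n}\geq\la u,(\delta+H/K)^{-n}u\ra\;\longrightarrow\;
\int_{SU(N)^g}(\delta+F)^{-n}.
\end{equation}
The smooth nonnegative function $F$ has a zero on $SU(N)^g$, and
$2n\geq\dim SU(N)^g$. So the integral tends to infinity as $\delta\to0$.
This gives the first assertion.

For the second one we are free to choose convenient generators. We take
real elements $p_1,\ldots,p_n\in I_u$ and $x_1,\ldots,x_n\in\fm$ whose
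differentials at $\rho$ form a Darboux basis, and we take all the
remaining generators in $\fm^2$. Let $Q_j$ be the operator $Y_i$ which
corresponds to $x_j$. Let $P_j$ be $\sqrt K$ times a lift of $p_j$ which
kills $u$. Since $p_j$ is real, $P_j^*-P_j\in K^{-1/2}\fS$. We use
$(P_j+P_j^*)/2$ as the operator $Y_i$ which corresponds to $p_j$.

Proposition~\ref{facts}(c) and eq.~(\ref{taylor}) give, with
$\kappa=\pm i/2\pi$,
\begin{equation}
[P_j,Q_j]=\kappa+K^{-1/2}O_1,\qquad[P_j,H]=2\kappa Q_j+K^{-1/2}O_2 .
\end{equation}
We substitute this into
$[P_j,R^n]=-\sum_{l=1}^nR^l[P_j,H]R^{n+1-l}$ and move $Q_j$ to the left,
using $[Q_j,R]=O_{-3}$. The result is
\begin{equation}\label{radial}
\sum_{j=1}^n[P_j,Q_jR^n]=\kappa n\Big(R^n-2\sum_jQ_j^2R^{n+1}\Big)
+O_{-2n-2}+K^{-1/2}O_{-2n+1}.
\end{equation}

Take the expectation value of this identity in the state $u$. Call a
number small if its modulus is at most
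$C(\|u\|^2_{-n-1}+K^{-1/2}\|u\|^2_{-n+1/2})$. The last two terms of
eq.~(\ref{radial}) give small numbers. So does the left side, because
$P_ju=0$ and $P_j^*u\in K^{-1/2}\fS u$. Next, $H-\sum Q_j^2$ is the sum of
$1$ and the squares of the other $Y_i$. If $Y_i$ corresponds to $p_j$, then
$Y_iu\in K^{-1/2}\fS u$. If it corresponds to a generator in $\fm^2$, then
$Y_i=K^{-1/2}O_2$ by eq.~(\ref{taylor}). In both cases
$\la u,Y_i^2R^{n+1}u\ra$ is small. Thus $\sum Q_j^2$ may be replaced by $H$
in eq.~(\ref{radial}), and we conclude that
\begin{equation}
\|u\|^2_{-n}\leq C\big(\|u\|^2_{-n-1}+K^{-1/2}\|u\|^2_{-n+1/2}\big).
\end{equation}

Splitting the spectrum of $H$ at $\delta^2K$ shows that
\begin{equation}
K^{-1/2}\|u\|^2_{-n+1/2}\leq\delta\,\|u\|^2_{-n}+\delta^{1-2n}K^{-n}.
\end{equation}
We fix a small $\delta$. By the first assertion
$K^{-n}=o(\|u\|^2_{-n})$, so both terms can be absorbed in the left side.
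The proposition is proved.

\medskip
Suppose now that $\rho$ extends over both handlebodies, and put
\begin{equation}
\tilde u=u/\|u\|_{-n},\qquad\tilde v=v/\|v\|_{-n}.
\end{equation}
By eqs.~(\ref{trunc}) and~(\ref{tighteq}), the sequence
$1_{H\leq\Lambda}\tilde u$ is a nonzero element of $\cS$ when $\Lambda$ is
large. Hence the space of ground states has dimension exactly $1$. By
Subsection~\ref{limit} we can identify $\cS$ with a subspace of the
Schwartz space of $\RR^n$ which contains all eigenfunctions of the
oscillator~(\ref{osc}). The operators $Y(\alpha)$ act in the Schr\"odinger
representation, and $\lim\|\cdot\|_t$ is the Sobolev norm of that
oscillator. As momenta we take the Lagrangian subspace of $T^*_\rho\cM$
defined by $I_u$. As coordinates $x$ we take a Lagrangian subspace which is
transversal to those defined by $I_u$ and by $I_v$.

By eq.~(\ref{trunc}), the truncations of a sequence which is bounded in
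$\|\cdot\|_{-n}$ converge to it in $\|\cdot\|_{-n-1}$, uniformly in $K$.
Such a sequence therefore has a limit which is a tempered distribution.
Its norm $\|\cdot\|_{-n-1}$ and its scalar products with elements of $\cS$
converge to those of the limit. The limits of $\tilde u$ and $\tilde v$ are
nonzero by Proposition~\ref{tight}. By Proposition~\ref{facts}(d) they are
killed by the corresponding Lagrangian subspaces. Hence they are
\begin{equation}\label{waves}
u_\infty(x)=c,\qquad v_\infty(x)=c'e^{iQ(x)},\qquad c\,c'\neq0,
\end{equation}
where $Q$ is a real quadratic form, which may be degenerate.

\section{Estimates of the Localized Invariant}\label{s4}

We use the Heegaard surface which contains $\cL$, and the operators $X_l$
and $\Phi$ of eqs.~(\ref{X}) and~(\ref{Phi}). Both estimates come from
integration by parts. Given finitely many operators $P_i\in\fL$, put
\begin{equation}
|\psi|_{t,r}=\sum_{w}\|w\psi\|_t ,
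\end{equation}
where $w$ runs over the words of length at most $r$ in the $P_i$ and the
$X_l$. For $t=0$ this does not involve a point of $\cM$. We write $P^\beta$
for words in the $P_i$ alone. Then
\begin{equation}\label{PhiP}
|\Phi\psi|_{t,r}\leq C\sum_{|\beta|\leq r}\|P^\beta\psi\|_t .
\end{equation}
Indeed, by eq.~(\ref{comm}) every word $w$ is a sum of terms
$bP^\beta X^\gamma$ with $b\in\fB$ and $|\beta|\leq r$. The operator
$X^\gamma\Phi$ is tame by Lemma~\ref{schw}. Moving $P^\beta$ to the right of
it produces only tame coefficients, and these have order $0$.

\subsection{An Upper Estimate}

Under the hypothesis of Proposition~\ref{upper}, eq.~(\ref{RM}) and the
Nullstellensatz show that $I_u$, $I_v$ and the elements $W_{\cL_j}-a_j$
generate the unit ideal of $\cR$. We lift this relation with the help of
Proposition~\ref{facts}(b,d):
\begin{equation}
\sqrt K=P'+P+\sum_lb_lX_l+b,\qquad Pu=0,\quad P'^*v=0 .
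\end{equation}
Here $P,P'\in\fL$ and $b_l,b\in\fB$. The operator $D=1-K^{-1/2}P'$ satisfies
\begin{equation}
\la v,D\psi\ra=\la v,\psi\ra,\qquad
|D\psi|_{0,r}\leq CK^{-1/2}|\psi|_{0,r+1}.
\end{equation}
Consequently, by eq.~(\ref{PhiP}),
\begin{equation}
|\la v,\Phi u\ra|\leq\|D^r\Phi u\|\leq CK^{-r/2}|\Phi u|_{0,r}
\leq CK^{-r/2}
\end{equation}
for every $r$. Since $|c_K|$ grows at most as a power of $K$,
Proposition~\ref{upper} follows from eq.~(\ref{Phi}).

\subsection{A Lower Estimate}

Under the hypothesis of Proposition~\ref{lower}, $\rho$ is a point of $\cM$
which extends over both handlebodies. The elements $W_{\cL_j}-a_j$
generate its maximal ideal in $\cR(M)$. So together with $I_u$ and $I_v$
they generate $\fm$. We lift the resulting expressions for
$f_i-f_i(\rho)$:
\begin{equation}
Y_i=P'_i+P_i+\sum_lb_{il}X_l+b_i,\qquad P_iu=0,\quad P_i'^*v=0 .
\end{equation}
Here $P_i$ and $P'_i$ are $\sqrt K$ times lifts of elements of $I_u$ and
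$I_v$, and $b_{il},b_i\in\fB$. This time we put
\begin{equation}
D=1-\sum_iP'_i\,Y_iR=R+\sum_i\Big(P_i+\sum_lb_{il}X_l+b_i\Big)Y_iR .
\end{equation}
The first expression shows that $\la v,D\psi\ra=\la v,\psi\ra$. The second
one and Lemma~\ref{orders} show that
$|D\psi|_{t+1,r}\leq C|\psi|_{t,r+1}$. We apply $D$ to $\Phi\psi$ exactly
$2n+1$ times and use eq.~(\ref{PhiP}). For every $\psi\in\cH_K$ this gives
\begin{equation}\label{key}
|\la\tilde v,\Phi\psi\ra|\leq\|D^{2n+1}\Phi\psi\|_n
\leq C\sum_{|\beta|\leq2n+1}\|P^\beta\psi\|_{-n-1}.
\end{equation}
In particular the numbers $\la\tilde v,\Phi\tilde u\ra$ are bounded. Let
$\lambda$ be their limit along the ultrafilter. We claim that
$\lambda\neq0$.

By eq.~(\ref{taylor}), the $P_i$ act on $\cS$ as constant vector fields on
$\RR^n$. The $X_l$ act as commuting real linear combinations of coordinates
and momenta. The operator $e^{i\xi\cdot X}$ acts as the corresponding Weyl
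operator. To see this, apply it to an eigenfunction $\phi$ of the
oscillator. The remainder of its Taylor series is at most
$\|(\xi\cdot X)^r\phi\|/r!$ at each level, and the limit of this bound
tends to zero as $r\to\infty$. Moreover, $e^{i\xi\cdot X}\phi$ is Lipschitz
in $\xi$ uniformly in $K$, so the formula
\begin{equation}\label{fourier}
\Phi=\pi^{-m}\int_{\RR^{2m}}e^{-|\xi|^2}\,e^{2i\xi\cdot X}\,d\xi
\end{equation}
passes to the limit. It defines a continuous operator $\Phi_\infty$ on the
Schwartz space.

Now substitute $\psi=\tilde u-\phi$ with $\phi\in\cS$ into eq.~(\ref{key})
and take the limit:
\begin{equation}\label{approx}
|\lambda-\la v_\infty,\Phi_\infty\phi\ra|\leq
C\sum_{|\beta|\leq2n+1}\|P^\beta(u_\infty-\phi)\|_{-n-1}.
\end{equation}
By continuity this holds for every Schwartz function $\phi$. We choose
$\phi=c\,e^{-\epsilon|x|^2}$. As $\epsilon\to0$, the function
$u_\infty-\phi$ and each of its derivatives stay bounded and tend to zero
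pointwise. The norm $\|\cdot\|_{-n-1}$ is dominated by the $L^2$ norm of the
product with $(1+|x|)^{-n-1}$. So the right side of eq.~(\ref{approx})
tends to zero.

A Weyl operator is a translation followed by multiplication by a phase.
Therefore eqs.~(\ref{waves}) and~(\ref{fourier}) give
\begin{equation}
\lambda=\lim_{\epsilon\to0}\;\frac{c\,\overline{c'}}{\pi^{m}}
\int\exp\big(-|\xi|^2-\epsilon|x+T\xi|^2+iS(x,\xi)\big)\,dx\,d\xi ,
\end{equation}
where the linear map $T$ and the real quadratic form $S$ do not depend on
$\epsilon$. This is an absolutely convergent gaussian integral. Its modulus
is a fixed power of $\pi$ times $|\det G_\epsilon|^{-1/2}$, where
$G_\epsilon$ is the matrix of the exponent. That matrix stays bounded as
$\epsilon\to0$. Hence $\lambda\neq0$.

The ultrafilter was arbitrary, so $|\la\tilde v,\Phi\tilde u\ra|$ is
bounded away from zero for large $K$. By the first assertion of
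Proposition~\ref{tight},
\begin{equation}
|\tau_K(M,\cL;a)|\geq\|u\|_{-n}\,\|v\|_{-n}\,
|\la\tilde v,\Phi\tilde u\ra|\geq K^{-n}
\end{equation}
for all large $K$. This completes the proof of Proposition~\ref{lower}.

\section{Marked Homology Spheres}\label{s5}

\subsection{Recovering the Fundamental Group}

We begin with a statement in which only one of the two embeddings has to
be a marking.

\begin{proposition}\label{onesided}
Let $i:V\to M$ and $i':V\to M'$ be orientation preserving embeddings of a
handlebody in integer homology spheres. Suppose that $i$ is a marking and
that eq.~(\ref{hyp}) holds for a given $N$ and all framed oriented knots
$\cK\subset V$. Then for every irreducible representation
$\rho:\pi_1(M)\to SU(N)$ there is a representation
$\rho':\pi_1(M')\to SL(N,\CC)$ such that $\rho\circ i_*$ and
$\rho'\circ i'_*$ have the same character.
\end{proposition}

By Corollary~\ref{series}, the equality
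\begin{equation}\label{equal}
\tau_K(M,i(\cL))=\tau_K(M',i'(\cL))
\end{equation}
holds for all $K>N$ when $\cL$ is a knot in $V$. A link with several
components is the term $\cL_0$ of a relation~(\ref{skein}) in which
$\cL_\pm$ have one component less. The invariant of the empty link is that
of the unknot divided by a nonzero constant. So eq.~(\ref{equal}) holds
for all links in $V$.

Choose a link $\cL\subset V$ such that the traces of its components
generate $\cR(V)$. They also generate $\cR(M)$, because $i_*$ is onto. Put
$a_j=\Tr\rho(i(\cL_j))$. Applying eq.~(\ref{equal}) to the cables of $\cL$
we get
\begin{equation}
\tau_K(M,i(\cL);a)=\tau_K(M',i'(\cL);a).
\end{equation}
By Proposition~\ref{lower} the modulus of the left side is bounded below by
a power of $K$. Hence the hypothesis of Proposition~\ref{upper} fails for
the right side. This means that $\Tr\rho'(i'(\cL_j))=a_j$ for some $\rho'$
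and all $j$. These traces generate $\cR(V)$, so the two characters of
$\pi_1(V)$ coincide.

\medskip
We now come to the main result.

\begin{proposition}\label{main}
Let $i:V\to M$ and $i':V\to M'$ be markings of integer homology spheres.
Suppose that
\[
\ztr(M,i(\cK))=\ztr(M',i'(\cK))
\]
for all $N\geq2$ and all framed oriented knots $\cK\subset V$. Then there is
an isomorphism $\varphi:\pi_1(M)\to\pi_1(M')$ such that
$i'_*=\varphi\circ i_*$. The manifolds $M$ and $M'$ have the same prime
summands up to orientation. In particular, if $M$ is irreducible, then $M'$
is diffeomorphic to $M$.
\end{proposition}

Let $w\in\pi_1(V)$ and $i_*(w)\neq1$. Fundamental groups of closed
3-manifolds are residually finite, by Hempel's theorem and
geometrization~\cite{He,AFW}. So $i_*(w)$ survives in a finite quotient of
$\pi_1(M)$, and it acts nontrivially in some irreducible unitary
representation $\rho$ of that quotient. The group $\pi_1(M)$ is perfect.
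Therefore $\rho$ has dimension $N\geq2$ and takes values in $SU(N)$. A
unitary matrix of trace $N$ is the identity, so $\Tr\rho(i_*(w))\neq N$. By
Proposition~\ref{onesided}, $\Tr\rho'(i'_*(w))\neq N$, and thus
$i'_*(w)\neq1$.

Exchanging the two manifolds we obtain eq.~(\ref{concl}), which defines
$\varphi$. The fundamental group of a closed orientable 3-manifold
determines the groups of its prime summands. It also determines each
summand up to diffeomorphism unless that summand is a lens
space~\cite[Section 2.1]{AFW}. A homology sphere has no lens space
summands, and the proposition is proved.

\subsection{Two Corollaries}

The first corollary says that the 3-sphere is recognized by the
perturbative invariants of its links.

\begin{corollary}
Every integer homology sphere $M\neq S^3$ contains a framed link $\cL$ with
the following property. For some $N$, there is no framed link in $S^3$ whose
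cables have the same series $\ztr$ as the corresponding cables of $\cL$.
\end{corollary}

By the Poincar\'e conjecture $\pi_1(M)$ is nontrivial. As above, it has an
irreducible representation $\rho$ in some $SU(N)$ with $N\geq2$. Choose
$\cL$ and $a$ as in Proposition~\ref{lower}. The numbers $a_j$ determine the
character of $\rho$, so they are not all equal to $N$. Hence
Proposition~\ref{upper} applies to this $a$ and to every link in $S^3$ with
the same number of components. The localized invariants of such a link
differ from those of $\cL$ for large $K$. By Corollary~\ref{series}, the
series of some pair of cables differ too.

\medskip
The second corollary concerns the ordinary $SU(N)$ polynomials of links in
$S^3$. It does not use Proposition~\ref{habiro}.

\begin{corollary}
Let $T$ be a solid torus, and let $i,i':V\sqcup T\to S^3$ be orientation
preserving embeddings. Suppose that they take $T$ to 0-framed neighborhoods
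of hyperbolic knots $\cK,\cK'$, and map $\pi_1(V)$ onto the groups of these
knots. Suppose also that $i(\cL)$ and $i'(\cL)$ have the same $SU(N)$
polynomials for all $N$ and all framed oriented links
$\cL\subset V\sqcup T$. Then $\cK'$ is $\cK$ or its mirror image, as an
unoriented knot.
\end{corollary}

Links in $T$ span the state space of the torus. So the gluing formula gives
eq.~(\ref{equal}) for the homology spheres obtained by $1/r$ surgeries on
$\cK$ and $\cK'$, both marked by $V$. The proofs of
Propositions~\ref{onesided} and~\ref{main} used their hypothesis only
through that equation. Hence an element of $\pi_1(V)$ dies in one of these
two manifolds if and only if it dies in the other.

By Thurston's Dehn filling theorem~\cite{Th}, the holonomies of the filled
manifolds converge to a faithful representation of the knot group as
$r\to\infty$. So an element which dies for all $r$ is trivial in the knot
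group. It follows that the two knot groups are isomorphic. Mostow-Prasad
rigidity and the Gordon-Luecke theorem~\cite{GLu} finish the proof.

\section{Discussion}\label{s6}

The trivial connection contribution is defined without reference to any
other flat connection. Our results show that it nevertheless records all
irreducible unitary ones, when it is regarded as a function of Wilson
loops. Integrality carries the information from the power series to the
roots of unity, and the large $K$ limit makes it visible there. The
argument does not assume that Witten's invariant has an asymptotic
expansion.

The conjecture for unmarked homology spheres remains open, and so does the
question whether the series of the empty link detect $S^3$. Wilson loops
enter our proof in order to isolate one flat connection. If the loops do
not generate $\pi_1(M)$, then several connections may have the same traces
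on them, and we cannot rule out a cancellation among their contributions.

Two further limitations should be stated. We have estimated only the
modulus of the localized invariant. For this reason
Proposition~\ref{main} says nothing about the orientations of the prime
summands. One expects the phase to contain the factor
$e^{2\pi iK\,{\rm CS}(\rho)}$, which is sensitive to orientation, but we
have not proved this. Also, Propositions~\ref{upper} and~\ref{lower} hold
for all closed oriented 3-manifolds, whereas Proposition~\ref{main} is
restricted to integer homology spheres. An extension to the rational
homology spheres of~\cite{Ro} would require a substitute for
Proposition~\ref{habiro} and a treatment of reducible connections.

\end{document}
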